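\documentclass[reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\ud}{\mathrm{d}}
\def\inn#1#2{\langle#1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Dec}{Dec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
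\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Maximal averages in arbitrary codimension]{Maximal averages over submanifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The maximal function over dilates of a finite type submanifold of $\R^n$, of any dimension and codimension, is shown to be bounded on $L^p$ for $p>\max\{2,\fh\}$, where $\fh$ is an algebraic invariant of the tangent cones to hyperplane sections. For translation-dilation invariant manifolds this gives the exact range whenever $\fh\geq 2$, and proves the Fourier decay conjecture of Stein and Iosevich--Sawyer. The helical maximal theorem in all dimensions is a special case. The proof uses biorthogonality, Macaulay's theory of complete intersections and a self-improving estimate for an X-ray transform.
\end{abstract}

\maketitle

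\section{Introduction}

\subsection{Main results}

Let $U\subseteq\R^k$ be open, let $\Phi\colon U\to\R^n$ be smooth and let $\chi\in C^\infty_c(U)$ have support $K$. Throughout, $\Phi$ is of \textit{finite type}: for some $L\in\N$,
\begin{equation}\label{eq: type}
\mathrm{span}\{\partial^\beta\Phi(w):1\leq|\beta|\leq L\}=\R^n\qquad\textrm{for all $w\in K$.}
\end{equation}
For Schwartz functions $f$ set
\begin{equation*}
A_tf(x):=\int_{\R^k}f(x-t\Phi(w))\chi(w)\,\ud w\quad\textrm{and}\quad M_\Phi f(x):=\sup_{t>0}|A_tf(x)|.
\end{equation*}

When $k=1$ and $L=n$ this is the helical maximal function, which is bounded on $L^p$ exactly for $p>n$. The case $n=2$ is due to Bourgain~\cite{Bourgain}. The case $n=3$ was settled in~\cite{KLO} and~\cite{BGHS}, after~\cite{PS}, and the corresponding off-diagonal bounds were found by Beltran, Duncan and Hickman~\cite{BDH}. The case $n=4$ is in~\cite{GMO}. Following~\cite{OW}, Gan, Oh and Shin~\cite{GOS} recently treated every $n$.

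We ask what takes the place of the exponent $n$ for a general manifold. Let $\mu$ be the push-forward of $\chi(w)\,\ud w$ under $\Phi$ and suppose
\begin{equation}\label{eq: decay}
|\hat\mu(\xi)|\lesssim(1+|\xi|)^{-\rho}.
\end{equation}
If $\rho>1/2$, then $M_\Phi$ is bounded on $L^2$ by a theorem of Rubio de Francia~\cite{RdF}. If $0<\rho\leq1/2$, the expected range is $p>1/\rho$. For hypersurfaces this is a conjecture of Stein and of Iosevich and Sawyer~\cite{IS}. It is known for $\rho=1/2$~\cite{Oh} and for transversal finite type surfaces in $\R^3$~\cite{IKM}; see also~\cite{IT}. The statement makes sense in any codimension, and the helical maximal theorem is the instance $k=1$, $\rho=1/n$.

To state the results, write
\begin{equation*}
P_\zeta(w):=\inn{\xi}{\Phi(w)}+\tau\qquad\textrm{for $\zeta=(\xi,\tau)\in\R^n\times\R$.}
\end{equation*}
A \textit{form} is a non-zero homogeneous polynomial. For a form $Q$ and a subspace $E$, let $\ord_EQ$ be the order to which $Q$ vanishes along $E$.

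\begin{definition}\label{def: tangent}
A real form $Q$ on $\R^k$ of positive degree is a \textit{tangent form} of $\Phi$ if there are $w_i\in K$, $r_i\to0$ and $\zeta_i\in\R^{n+1}$ with $P_{\zeta_i}(w_i+r_i\,\cdot\,)\to Q$ uniformly on $[-1,1]^k$. We put
\begin{equation*}
\fh:=\sup\Big\{\frac{\ord_EQ}{\codim E}:\textrm{$Q$ a tangent form, $E\subsetneq\R^k$ a subspace}\Big\}.
\end{equation*}
\end{definition}

Tangent forms have degree at most $L$ (see \S\ref{subsec: taylor}), so $\fh\leq L$.

\begin{theorem}\label{thm: main}
The operator $M_\Phi$ is bounded on $L^p(\R^n)$ for all $p>\max\{2,\fh\}$.
\end{theorem}

For non-degenerate curves $\fh=n$, and we recover the theorem of~\cite{GOS}. For $k\geq2$ the exponent $\fh$ can be smaller, by a factor of $k$, than the highest order of contact of the manifold with a hyperplane.

Theorem~\ref{thm: main} is sharp for the standard higher dimensional analogues of the moment curve. Say $\Phi$ is \textit{translation-dilation invariant} (cf.~\cite{PPW}) if $1,\Phi_1,\dots,\Phi_n$ are linearly independent polynomials whose span $V$ is invariant under translations and under the dilations $w\mapsto sw$. The \textit{rank} of a form $Q$ is the number of variables on which it really depends, that is, the codimension of
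\begin{equation*}
E_Q:=\{e:\partial_eQ=0\}.
\end{equation*}

\begin{theorem}\label{thm: TDI}
Let $\Phi$ be translation-dilation invariant and $\chi\geq0$ be non-zero. Then
\begin{equation}\label{eq: h TDI}
\fh=\max\Big\{\frac{\deg Q}{\rank Q}:\textrm{$Q\in V$ a form of positive degree}\Big\}.
\end{equation}
\begin{enumerate}[i)]
\item If $\fh\geq2$ and $1<p<\infty$, then $M_\Phi$ is bounded on $L^p$ if and only if $p>\fh$.
\item If \eqref{eq: decay} holds for some $0<\rho\leq1/2$, then $M_\Phi$ is bounded on $L^p$ for all $p>1/\rho$.
\end{enumerate}
\end{theorem}

The table gives three examples, with $k,d\geq2$.
\begin{center}
\begin{tabular}{l|c|c}
$V$ & order of contact & $\fh$\\ \hline
polynomials of degree at most $d$ & $d$ & $d$\\
polynomials of degree at most $d$ in each variable & $kd$ & $d$\\
harmonic polynomials of degree at most $d$ & $d$ & $d/2$
\end{tabular}
\end{center}

Two further consequences involve no symmetry. Following~\cite{KM}, a function $P$ is \textit{$(C,\alpha)$-good} on $U$ if $|\{w\in B:|P(w)|<s\sup_B|P|\}|\leq Cs^\alpha|B|$ for all balls $B\subseteq U$ and all $s>0$. This is the scale-invariant version of the sublevel set estimate implied by \eqref{eq: decay}.

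\begin{corollary}\label{cor: good}
\begin{enumerate}[i)]
\item If every $P_\zeta$ is $(C,\alpha)$-good on $U$, then $M_\Phi$ is bounded on $L^p$ for all $p>\max\{2,1/\alpha\}$.
\item Let $N\geq4$, let $\Phi\colon U\subseteq\C\to\C^N$ be holomorphic with $\Phi',\dots,\Phi^{(N)}$ linearly independent at every point, and let $\chi\geq0$ be non-zero. For $1<p<\infty$, the operator $M_\Phi$ is bounded on $L^p(\C^N)$ if and only if $p>N/2$.
\end{enumerate}
\end{corollary}

We do not prove the Fourier decay conjecture for all manifolds. The invariant $\fh$ is defined by isotropic blow-ups and can exceed $1/\rho$ at anisotropic singularities. For instance, the graph of $1+w_1^4+w_2^6$ near the origin has $\fh=4$, whereas its critical exponent is $12/5$ by~\cite{IKM}.

\subsection{Methodology}

We regard $A_tf$ as an X-ray transform, with a separate input for each direction $(\Phi(w),1)$, and sort frequencies according to the Taylor jet of $P_\zeta$ at $w$. At all but boundedly many scales, a single Taylor term dominates. The space-time frequencies then lie near the set of translates of one tangent form $Q$. Freezing $Q$ in this way is an instance of the iteration of Pramanik and Seeger~\cite{PS}.

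The first ingredient is a decoupling inequality for these translates, valid for an arbitrary form $Q$. An algebraic lemma produces a high power of a \textit{complex} linear form among the derivatives of $Q$. Hence the set of translates projects onto a real or complex moment curve, and we can induct on the fibres. On the curve we need only C\'ordoba--Fefferman biorthogonality, as in~\cite{GGPRY, BBH}. The deeper decoupling theorems for moment manifolds~\cite{BDG, GZK} are not used.

The second ingredient is a weighted version of this inequality, which is a form of refined decoupling~\cite{GIOW}. The idea of pairing refined decoupling with a Kakeya-type bound for the square function comes from~\cite{GOS}, where the latter bound is proved by the high-low method and induction on the exponent. In our formulation the square function is dominated by the X-ray transform that we set out to estimate, so the bound improves itself. This gives a sharp estimate on $L^{h+1}$, where $h=\max\{2,\fh\}$. Interpolation with $L^2$ then lowers the exponent by exactly one.

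\subsection{Notational conventions}

We use $\hat f(\xi)=\int e^{-i\inn{x}{\xi}}f(x)\,\ud x$, and call $\supp\hat f$ the \textit{spectrum} of $f$. Fourier multiplier operators are written $m(D)$. If $\psi\in C_c^\infty$ and $\cL$ is an affine map, then $\psi\circ\cL$ is the Fourier transform of a measure of mass $O(\|\hat\psi\|_1)$. It is therefore a multiplier on every $L^p$, uniformly in $\cL$.

Implied constants may depend on $\Phi$, $\chi$ and the Lebesgue exponents; other dependences are shown by subscripts. Every finite dimensional space of polynomials carries a fixed Euclidean norm. After altering $\Phi$ outside a neighbourhood of $K$, we assume $\Phi\in C^\infty_c(\R^k;\R^n)$. For a function $u$ on $\R^n\times\R$ we write $u^*(x):=\sup_{1\leq t\leq2}|u(x,t)|$. In \S\S\ref{sec: red}--\ref{sec: conclude} we fix $h:=\max\{2,\fh\}$.

\subsection{Organisation of the paper}
\begin{itemize}
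\item \S\ref{sec: dec} states the decoupling theorem for translates of a form.
\item \S\ref{sec: red} reduces Theorem~\ref{thm: main} to a frequency localised bound and formulates the estimates behind it.
\item \S\ref{sec: basic} analyses the multipliers and proves a counting lemma.
\item \S\ref{sec: weighted} proves the weighted estimate.
\item \S\ref{sec: xray} proves the X-ray estimate.
\item \S\ref{sec: conclude} completes the proof of Theorem~\ref{thm: main}.
\item \S\ref{sec: nec} gives the necessary condition and deduces Theorem~\ref{thm: TDI} and Corollary~\ref{cor: good}.
\item Appendix~\ref{sec: appendix} proves the decoupling theorem.
\end{itemize}

\section{Decoupling for translates of a form}\label{sec: dec}

\begin{definition}
Let $\{\Sigma_i\}$ be a finite family of compact subsets of a finite dimensional real affine space $\bA$, and let $2\leq p\leq\infty$. We denote by $\Dec_p\{\Sigma_i\}$ the least constant $C$ such that
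\begin{equation*}
\Big\|\sum_iu_i\Big\|_{L^p(\R^N)}\leq C\Big(\sum_i\|u_i\|_{L^p(\R^N)}^2\Big)^{1/2}
\end{equation*}
whenever $N\in\N$, the map $\cL\colon\R^N\to\bA$ is affine, and each $u_i\in L^1\cap L^\infty$ has spectrum in $\cL^{-1}(\Sigma_i)$.
\end{definition}

Three properties are immediate. First, $\Dec_p\{\Sigma_i\}\leq\Dec_p\{\Sigma_i'\}$ if an affine map sends each $\Sigma_i$ into $\Sigma_i'$. Second, one may decouple into groups of sets and then within each group, multiplying the constants. Third, $\Dec_p$ is at most the square root of the number of sets.

Let $Q$ be a complex-valued form of degree $m\geq1$ on $\R^k$. Let $\bA_Q$ be the affine space of complex polynomials $P$ with $\deg(P-Q)<m$. For a bounded set $B\subset\R^k$, let $\Sigma_\eta(B)$ be the closed $\eta$-neighbourhood in $\bA_Q$ of $\{Q(\,\cdot\,-a):a\in B\}$. For dyadic $0<\delta\leq1$, let $\cD_\delta$ be the partition of $[0,1)^k$ into dyadic cubes of side $\delta$.

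\begin{theorem}\label{thm: dec}
Let $h\geq1$ and suppose $\ord_EQ\leq h\codim E$ for every subspace $E\subseteq\R^k$. Then for all $\varepsilon>0$,
\begin{equation*}
\Dec_{2h}\{\Sigma_{\delta^m}(B):B\in\cD_\delta\}\lesssim_{Q,\varepsilon}\delta^{-\frac k2+\frac m{2h}-\varepsilon}.
\end{equation*}
\end{theorem}

The gain over the trivial bound $\delta^{-k/2}$ depends only on the degree of $Q$. The proof is in Appendix~\ref{sec: appendix}.

\section{Initial reductions}\label{sec: red}

\subsection{Frequency localisation}

Let $\beta_0\in C_c^\infty(\R^n)$ equal $1$ on $B(0,1)$ and vanish outside $B(0,2)$, and put $\beta:=\beta_0-\beta_0(2\,\cdot\,)$.

\begin{proposition}\label{prop: loc}
Let $h<p\leq h+1$. There is $c>0$ such that, for $R\geq2$ and $f\in L^2\cap L^\infty$,
\begin{equation*}
\int_{\R^n}\sup_{1\leq t\leq2}|A_t\beta(D/R)f(x)|^p\,\ud x\lesssim R^{-c}\|f\|_\infty^{p-2}\|f\|_2^2.
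\end{equation*}
\end{proposition}

\begin{proof}[Proof (of Theorem~\ref{thm: main})]
Apply Proposition~\ref{prop: loc} to characteristic functions and use real interpolation with the trivial $L^\infty$ bound. For every $h<p<\infty$, the operator $f\mapsto\sup_{1\leq t\leq2}|A_t\beta(D/R)f|$ then has $L^p$ norm $O(R^{-c_p})$ with $c_p>0$.

For $2^j\leq t\leq2^{j+1}$ write $f=\beta_0(2^jD)f+\sum_{l\geq1}\beta(2^{j-l}D)f$. The first term contributes at most a multiple of the Hardy--Littlewood maximal function. For fixed $l$, bound the supremum in $j$ by an $\ell^p$ sum and rescale. As $p\geq2$, the resulting $L^p$ norm is
\begin{equation*}
\lesssim2^{-c_pl}\Big(\sum_{j\in\mathbb{Z}}\|\beta(2^{j-l}D)f\|_p^p\Big)^{1/p}\lesssim2^{-c_pl}\|f\|_p,
\end{equation*}
which is summable in $l$.
\end{proof}

\subsection{The X-ray transform}

For $g\in L^2\cap L^\infty(\R^n\times K)$ write $g_w:=g(\,\cdot\,,w)$ and
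\begin{equation*}
Tg(x,t):=\int_Kg_w(x-t\Phi(w))\,\ud w.
\end{equation*}

\begin{proposition}[X-ray estimate]\label{prop: xray}
Let $R\geq1$ and $\varepsilon>0$. If each $g_w$ has spectrum in $\{|\xi|\leq R\}$, then
\begin{equation}\label{eq: xray}
\int_{\R^n}\big((Tg)^*\big)^{h+1}\lesssim_\varepsilon R^\varepsilon\|g\|_\infty^{h-1}\|g\|_2^2.
\end{equation}
\end{proposition}

\subsection{Microlocal decomposition}\label{subsec: decomp}

Let $J_j(\xi,w)$ be the homogeneous part of degree $j$ in the Taylor expansion of $\inn{\xi}{\Phi}$ at $w$. It depends linearly on $\xi$, and \eqref{eq: type} gives
\begin{equation}\label{eq: jets}
\sum_{j=1}^L|J_j(\xi,w)|\sim|\xi|\qquad\textrm{for $w\in K$.}
\end{equation}

Let $0<\kappa<1/2$ be a small parameter. On the space of real homogeneous polynomials of degree $j$, fix a smooth partition of unity $\{\psi_q\}$ adapted to a boundedly overlapping cover by balls $B(q,\kappa\max\{1,|q|\})$. For a tuple $\bq=(q_1,\dots,q_L)$ of centres, set
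\begin{equation*}
m_{\bq,w}(\xi):=\prod_{j=1}^L\psi_{q_j}(J_j(\xi,w)),\qquad d_j:=\max\{1,|q_j|\},\qquad\lambda:=\max_jd_j.
\end{equation*}
These multipliers sum to $1$ for each $w$ and are uniformly bounded on every $L^p$. The support of $m_{\bq,w}$ lies in
\begin{equation*}
\Omega_\bq(w):=\{\xi:|J_j(\xi,w)-q_j|\leq\kappa d_j\textrm{ for $1\leq j\leq L$}\},
\end{equation*}
and $1+|\xi|\sim\lambda$ on this set when $w\in K$. In particular, only $O_\kappa((\log2R)^L)$ tuples are needed for the frequencies $|\xi|\leq R$.

To each $\bq$ we attach the profile
\begin{equation*}
\phi(r):=\max_{1\leq j\leq L}d_jr^j\qquad\textrm{for $0<r\leq1$.}
\end{equation*}
Let $r_*$ be the largest $r\leq1$ for which $\phi(r)=d_1r$, and factorise
\begin{equation}\label{eq: lambda}
\lambda=\lambda_1\lambda_2,\qquad\lambda_2:=\max\{1,d_1r_*\}\leq d_1.
\end{equation}
Thus $\lambda_2$ measures the range of scales on which the phase is essentially linear.

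\subsection{Microlocalised estimates}\label{subsec: micro}

Say $g$ is \textit{adapted to $\bq$} if each $g_w$ has spectrum in $\Omega_\bq(w)$. Fix a Schwartz function $\varrho$ on $\R$ with spectrum in $[-1,1]$ and $|\varrho|\geq1$ on $[1,2]$, and put
\begin{equation}\label{eq: u}
G_w(x,t):=\varrho(t)g_w(x-t\Phi(w)),\qquad u:=\int_KG_w\,\ud w=\varrho\,Tg.
\end{equation}
Call $(w,\zeta)$ \textit{admissible} if $w\in K$, $\xi\in\Omega_\bq(w)$ and $|P_\zeta(w)|\leq1$. This holds for every $\zeta$ in the spectrum of $G_w$. Admissible pairs satisfy $\|\zeta\|_w\lesssim1$ for the norm
\begin{equation*}
\|\zeta\|_w:=\frac{|\zeta|}{\lambda}+|P_\zeta(w)|+\sum_{j=1}^L\frac{|J_j(\xi,w)|}{d_j}.
\end{equation*}
Let $\|\cdot\|_w^*$ be the dual norm on $\R^{n+1}$, and let $\omega_w$ be the probability density proportional to $(1+\kappa\|\cdot\|_w^*)^{-n-2}$. Define the square function
\begin{equation*}
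S:=\int_KS_w\,\ud w,\qquad S_w:=|G_w|^2*\omega_w.
\end{equation*}
Either $S$ is everywhere positive, or $S$ and $u$ vanish identically. In the latter case we read $|u|^{2h}S^{1-h}$ as $0$.

Given $\varepsilon>0$, there is a choice of $\kappa$ for which the next two results hold, uniformly in $\bq$.

\begin{proposition}[Weighted estimate]\label{prop: weighted}
If $g$ is adapted to $\bq$, then
\begin{equation*}
\int_{\R^{n+1}}|u|^{2h}S^{1-h}\lesssim_\varepsilon\lambda^{-1+\varepsilon}\|g\|_2^2.
\end{equation*}
\end{proposition}

\begin{lemma}[Counting lemma]\label{lem: count}
For all $\zeta=(\xi,\tau)$,
\begin{align}
\label{eq: count 1}|\{w\in K:\xi\in\Omega_\bq(w)\}|&\lesssim_\varepsilon\lambda^\varepsilon\lambda_1^{-1/h},\\
\label{eq: count 2}|\{w\in K:\textrm{$(w,\zeta)$ is admissible}\}|&\lesssim_\varepsilon\lambda^\varepsilon\lambda_1^{-1/h}\lambda_2^{-1}.
\end{align}
\end{lemma}

It is enough to prove both with $\lambda^{O(\varepsilon)}$ in place of $\lambda^\varepsilon$. We may also assume that an admissible pair exists, as there is otherwise nothing to prove.

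\section{Basic properties of the multipliers}\label{sec: basic}

\subsection{Taylor expansion}\label{subsec: taylor}

For $0<r\leq1$ we have
\begin{equation}\label{eq: taylor}
P_\zeta(w+r\,\cdot\,)=P_\zeta(w)+\sum_{j=1}^Lr^jJ_j(\xi,w)+O(|\xi|r^{L+1})\qquad\textrm{in $C^L([-1,1]^k)$.}
\end{equation}
If $w\in K$, the sum has norm $\gtrsim|\xi|r^L$ by \eqref{eq: jets}. Hence the remainder disappears from any limit as in Definition~\ref{def: tangent}, and tangent forms have degree at most $L$. By a diagonal argument, the tangent forms of degree $m$ and norm $1$ make up a compact set. We also record that
\begin{equation}\label{eq: remainder}
\lambda r^{L+1}\leq r\phi(r).
\end{equation}

\subsection{Steady scales}\label{subsec: steady}

Call a dyadic scale $r$ \textit{$m$-steady} if
\begin{equation*}
r\leq\kappa,\qquad1\leq\kappa d_mr^m\qquad\textrm{and}\qquad d_jr^j\leq\kappa d_mr^m\quad\textrm{for all $j\neq m$.}
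\end{equation*}
In this case $\phi(r)=d_mr^m$ and $d_m=|q_m|$.

Fix $\varepsilon>0$. To each tangent form $Q$ of norm $1$ attach a dyadic number $\delta_Q<1$, small in terms of $Q$, $\varepsilon$ and $\Phi$. Its only purpose is to absorb constants in the proofs of \eqref{eq: fraction} and \eqref{eq: step}, none of which depends on $\delta_Q$ or $\kappa$. For each $m\leq L$, cover the unit tangent forms of degree $m$ by finitely many open balls $B(Q,\delta_Q^{m+1})$. Let $\mathcal{T}$ be the finite set of all the centres. Finally, choose $\kappa$ so small that $\kappa\leq\delta_Q^{L+1}$ for all $Q\in\mathcal{T}$ and the next lemma holds.

\begin{lemma}\label{lem: normal}
If $r$ is $m$-steady, then there is $Q\in\mathcal{T}$ of degree $m$ with the following property. For every dyadic cube $B=b+r[0,1)^k$ and every admissible pair $(w,\zeta)$ with $w=b+ra\in B$,
\begin{equation}\label{eq: normal}
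\big\|\phi(r)^{-1}P_\zeta(b+r\,\cdot\,)-Q(\,\cdot\,-a)\big\|_{C^L([0,1]^k)}\lesssim\delta_Q^{m+1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq: taylor}, \eqref{eq: remainder} and steadiness, every admissible pair satisfies
\begin{equation*}
\phi(r)^{-1}P_\zeta(w+r\,\cdot\,)=q_m/|q_m|+O(\kappa)\qquad\textrm{in $C^L([-1,1]^k)$.}
\end{equation*}
So it suffices to show that $q_m/|q_m|$ lies in one of the chosen balls once $\kappa$ is small. Suppose this failed along a sequence $\kappa\to0$. Since $r\leq\kappa$, a subsequence of the forms $q_m/|q_m|$ would converge to a unit tangent form outside all of the balls, which is impossible.
\end{proof}

Let $\sigma$ be the least dyadic number with $\phi(\sigma)\geq1$. Then $\phi(\sigma)\sim1$ and $\lambda^{-1}\leq\sigma\leq1$. Define scales $1=r_0>r_1>\dots>r_N=\sigma$ as follows. If $r_i>\sigma$ is steady, let $r_{i+1}:=\delta_Qr_i$ with $Q$ from Lemma~\ref{lem: normal}. Otherwise let $r_{i+1}:=r_i/2$. A steady step does not jump over $\sigma$, because $\phi(\delta_Qr_i)\geq\delta_Q^L\kappa^{-1}\geq1$.

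Put $\theta_i:=\phi(r_{i+1})/\phi(r_i)$. Then
\begin{equation}\label{eq: theta}
\theta_i\geq\delta_Q^m\ \textrm{ at an $m$-steady step},\qquad\theta_i\geq2^{-L}\ \textrm{ otherwise},\qquad\prod_i\theta_i\sim\lambda^{-1}.
\end{equation}
There are only $O_\varepsilon(1)$ unsteady steps. Indeed, at an unsteady scale $r\geq\sigma$ either $r>\kappa$, or $\phi(r)<\kappa^{-1}$, or two of the monomials $d_jr^j$ are within a factor $\kappa^{-1}$ of each other. Each possibility accounts for $O(\log\kappa^{-1})$ dyadic scales.

\subsection{Counting stationary points}

\begin{proof}[Proof (of Lemma~\ref{lem: count})]
Let $W$ be the set in \eqref{eq: count 1} or \eqref{eq: count 2}, and let $W_i$ be the union of the dyadic cubes of side $r_i$ which meet $W$. Suppose $r_i$ is $m$-steady; in the case of \eqref{eq: count 1}, suppose also that $m\geq2$. We claim
\begin{equation}\label{eq: fraction}
|W_{i+1}|\leq\delta_Q^{\rank Q-\varepsilon}|W_i|.
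\end{equation}

Take points $w=b+r_ia$ and $w'=b+r_ia'$ of $W$ in the same cube. There are admissible pairs $(w,\zeta)$ and $(w',\zeta')$ such that $P_\zeta-P_{\zeta'}$ is constant, and in the case of \eqref{eq: count 2} this constant is zero. Subtract the two instances of \eqref{eq: normal}. The part of $Q(\,\cdot\,-a)-Q(\,\cdot\,-a')$ of degree $m-1$ is $\partial_{a'-a}Q$, so this has norm $O(\delta_Q^{m+1})$. Hence $\dist(a-a',E_Q)\lesssim_Q\delta_Q$. It follows that $W$ meets $O_Q(\delta_Q^{\rank Q-k})$ of the subcubes of side $r_{i+1}$, which gives \eqref{eq: fraction}.

Since $\ord_{E_Q}Q=m$, we have $\rank Q\geq m/h$. At a steady scale $r_i>r_*$ we have $m\geq2$, and the factor in \eqref{eq: fraction} is at most $\delta_Q^{-\varepsilon}\theta_i^{1/h}$. At a steady scale $r_i\leq r_*$ we have $m=\rank Q=1$, and the factor is at most $\delta_Q^{-\varepsilon}\theta_i$. At the remaining steps we use $|W_{i+1}|\leq|W_i|$.

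As $\phi(\max\{r_*,\sigma\})\sim\lambda_2$, the product of the $\theta_i$ with $r_i>r_*$ is $\sim_\varepsilon\lambda_1^{-1}$, and the product of the others is $\sim_\varepsilon\lambda_2^{-1}$. The product of the factors $\delta_Q^{-\varepsilon}$ is at most $\sigma^{-\varepsilon}\leq\lambda^\varepsilon$. Both estimates follow.
\end{proof}

\section{Proof of the weighted estimate}\label{sec: weighted}

We begin with two properties of $S_w$. The triangle inequality for $\|\cdot\|_w^*$ gives
\begin{equation}\label{eq: temperate}
S_w(X)\leq(1+\kappa\|X-Y\|_w^*)^{n+2}S_w(Y)\qquad\textrm{for all $X,Y\in\R^{n+1}$.}
\end{equation}
Also, $G_w$ has spectrum in $\{\|\zeta\|_w\lesssim1\}$, so it is reproduced by a Schwartz kernel adapted to the dual convex body. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq: majorant}
|G_w|^2\lesssim_\kappa S_w.
\end{equation}

For a dyadic cube $B$ put
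\begin{equation*}
u_B:=\int_{B\cap K}G_w\,\ud w,\qquad S_B:=\int_{B\cap K}S_w\,\ud w,\qquad I(B):=\int_{\R^{n+1}}|u_B|^{2h}S_B^{1-h}.
\end{equation*}
Cubes with $S_B\equiv0$ have $u_B\equiv0$ and are discarded. We shall use H\"older's inequality in the form
\begin{equation}\label{eq: holder}
\Big(\sum_ia_i^2\Big)^h\Big(\sum_is_i\Big)^{1-h}\leq\sum_ia_i^{2h}s_i^{1-h}\qquad\textrm{for $a_i\geq0$, $s_i>0$.}
\end{equation}
Together with the Cauchy--Schwarz inequality, this shows that if $B$ is partitioned into $\nu$ cubes $B'$, then
\begin{equation}\label{eq: trivial step}
I(B)\leq\nu^h\sum_{B'}I(B').
\end{equation}

\begin{lemma}
Let $r=r_i$ be $m$-steady, let $Q$ be as in Lemma~\ref{lem: normal} and write $\delta:=\delta_Q$. If $B$ has side $r$ and $B'$ ranges over its dyadic subcubes of side $\delta r$, then
\begin{equation}\label{eq: step}
I(B)\leq\delta^{-kh+m-3h\varepsilon}\sum_{B'}I(B').
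\end{equation}
\end{lemma}

\begin{proof}
Write $B=b+r[0,1)^k$ and define the norm
\begin{equation*}
\|\zeta\|_B:=\frac{|\zeta|}{\lambda}+\phi(r)^{-1}\|P_\zeta(b+r\,\cdot\,)\|_{C^L([0,1]^k)}.
\end{equation*}
For $w\in B$, \eqref{eq: taylor}, \eqref{eq: remainder} and the bound $\phi(r)\geq1$ give $\|\cdot\|_B\lesssim\|\cdot\|_w$. Hence $\|\cdot\|_w^*\lesssim\|\cdot\|_B^*$. By John's theorem there is an invertible linear map $\Lambda$ with $|\Lambda X|\sim\kappa\|X\|_B^*$. It follows from \eqref{eq: temperate} that
\begin{equation}\label{eq: temperate 2}
S_{B'}(X)\lesssim(1+|\Lambda(X-Y)|)^{n+2}S_{B'}(Y),
\end{equation}
and likewise for $S_B$.

Let $\varphi$ be a Schwartz function on $\R^{n+1}$ with spectrum in the unit ball and $|\varphi|\geq1$ on the unit ball. Put $\varphi_Y(X):=\varphi(\Lambda(X-Y))$, which has spectrum in $\{\|\zeta\|_B\lesssim\kappa\}$. Let $\cL\zeta\in\bA_Q$ be the sum of $Q$ and the Taylor polynomial of degree $m-1$, at the origin, of $\phi(r)^{-1}P_\zeta(b+r\,\cdot\,)$. The map $\cL$ is affine.

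By \eqref{eq: normal} and the bound $\kappa\leq\delta^{m+1}$, the map $\cL$ sends the spectrum of $u_{B'}\varphi_Y$ into $\Sigma_{\delta^m}(r^{-1}(B'-b))$. Since $h\geq\fh$, Theorem~\ref{thm: dec} applies to $Q$. Combining it with \eqref{eq: temperate 2} and \eqref{eq: holder},
\begin{align*}
\int_{|\Lambda(X-Y)|\leq1}|u_B|^{2h}S_B^{1-h}\,\ud X&\lesssim S_B(Y)^{1-h}\|u_B\varphi_Y\|_{2h}^{2h}\\
&\lesssim_{Q,\varepsilon}\delta^{-kh+m-2h\varepsilon}S_B(Y)^{1-h}\Big(\sum_{B'}\|u_{B'}\varphi_Y\|_{2h}^2\Big)^h\\
&\leq\delta^{-kh+m-2h\varepsilon}\sum_{B'}S_{B'}(Y)^{1-h}\|u_{B'}\varphi_Y\|_{2h}^{2h}.
\end{align*}
By \eqref{eq: temperate 2} again, the summand on the last line is
\begin{equation*}
\lesssim\int|u_{B'}(X)|^{2h}S_{B'}(X)^{1-h}(1+|\Lambda(X-Y)|)^{(n+2)(h-1)}|\varphi_Y(X)|^{2h}\,\ud X.
\end{equation*}
Now integrate in $Y$ and cancel the factor $|\det\Lambda|^{-1}$ from both sides. The implied constants do not depend on $\delta$ or $\kappa$, so they are absorbed by $\delta^{-h\varepsilon}$.
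\end{proof}

\begin{proof}[Proof (of Proposition~\ref{prop: weighted})]
Split $K$ among $O(1)$ unit cubes and descend through the scales $r_i$. Use \eqref{eq: step} at the steady steps and \eqref{eq: trivial step} at the $O_\varepsilon(1)$ others. By \eqref{eq: theta},
\begin{equation*}
\int|u|^{2h}S^{1-h}\lesssim_\varepsilon\sigma^{-kh}\lambda^{-1+3h\varepsilon}\sum_BI(B),
\end{equation*}
where $B$ ranges over the dyadic cubes of side $\sigma$. For such cubes, \eqref{eq: majorant} and the Cauchy--Schwarz inequality give $|u_B|^2\lesssim_\varepsilon\sigma^kS_B$. Therefore
\begin{equation*}
\sum_BI(B)\lesssim_\varepsilon\sigma^{kh}\int S=\sigma^{kh}\|\varrho\|_2^2\|g\|_2^2.\qedhere
\end{equation*}
\end{proof}

\section{Proof of the X-ray estimate}\label{sec: xray}

Let $\Psi_\lambda(X):=\lambda^{n+1}(1+\lambda|X|)^{-n-2}$. Since $\int\sup_t\Psi_\lambda(x,t)\,\ud x\lesssim\lambda$, every $F\geq0$ with $F\lesssim F*\Psi_\lambda$ satisfies
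\begin{equation}\label{eq: sobolev}
\int_{\R^n}F^*\lesssim\lambda\int_{\R^{n+1}}F.
\end{equation}
This applies to $F=|u|^2$ whenever $u$ has spectrum in $\{|\zeta|\lesssim\lambda\}$.

\begin{proof}[Proof (of Proposition~\ref{prop: xray})]
Let $\cN(R)$ be the least constant which can replace $R^\varepsilon$ and the implied constant in \eqref{eq: xray}. By \eqref{eq: sobolev} we have $\|(Tg)^*\|_2^2\lesssim R\|g\|_2^2$, and clearly $\|Tg\|_\infty\lesssim\|g\|_\infty$. Hence $\cN(R)\lesssim R$. With $\vartheta:=(h+1)/2h$, we shall prove that for all $\varepsilon>0$,
\begin{equation}\label{eq: bootstrap}
\cN(R)\lesssim_\varepsilon R^{2\varepsilon}\cN(2R)^{1-\vartheta}.
\end{equation}
Thus, if $\gamma$ is the infimum of the exponents $s\geq0$ with $\cN(R)\lesssim_sR^s$, then $\gamma\leq(1-\vartheta)\gamma$. So $\gamma=0$, as required.

Decompose $g_w=\sum_\bq m_{\bq,w}(D)g_w$. There are $O_\varepsilon((\log2R)^L)$ terms, so we may assume that $g$ is adapted to some $\bq$ with $\lambda\lesssim R$. Let $u$ and $S$ be as in \S\ref{subsec: micro} and put $F:=|u|^{2h}S^{1-h}$.

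The spectrum of $u$ lies in $\{|\zeta|\lesssim\lambda\}$, so $|u|^{2h}$ is dominated by its convolution with $\lambda^{n+1}(1+\lambda|\cdot|)^{-N}$ for any $N$. Moreover $\|X\|_w^*\leq\lambda|X|$, so \eqref{eq: temperate} gives $S(X)\leq(1+\lambda|X-Y|)^{n+2}S(Y)$. Hence $F\lesssim F*\Psi_\lambda$. By \eqref{eq: sobolev} and Proposition~\ref{prop: weighted},
\begin{equation}\label{eq: F}
\int F^*\lesssim_\varepsilon R^\varepsilon\|g\|_2^2.
\end{equation}

Next, let $\nu_w$ be the push-forward of $\omega_w$ under $(x,t)\mapsto x-t\Phi(w)$, and put $\tilde g_w:=|g_w|^2*\nu_w$. Then $S_w(x,t)\leq\|\varrho\|_\infty^2\,\tilde g_w(x-t\Phi(w))$, and so $S\lesssim T\tilde g$. The function $\tilde g_w$ has spectrum in $\{|\xi|\leq2R\}$. As $\nu_w$ is a probability measure, $\|\tilde g\|_\infty\leq\|g\|_\infty^2$ and $\|\tilde g\|_2^2\leq\|g\|_\infty^2\|g\|_2^2$. Therefore
\begin{equation}\label{eq: S}
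\int(S^*)^{h+1}\lesssim\cN(2R)\|g\|_\infty^{2h}\|g\|_2^2.
\end{equation}

Finally, $|u|^{h+1}=F^\vartheta(S^{h+1})^{1-\vartheta}$ and $2h(1-\vartheta)=h-1$. H\"older's inequality, \eqref{eq: F} and \eqref{eq: S} give
\begin{equation*}
\int\big((Tg)^*\big)^{h+1}\leq\int(u^*)^{h+1}\lesssim_\varepsilon R^\varepsilon\cN(2R)^{1-\vartheta}\|g\|_\infty^{h-1}\|g\|_2^2.
\end{equation*}
Summing over $\bq$ proves \eqref{eq: bootstrap}.
\end{proof}

\section{Concluding the argument}\label{sec: conclude}

\begin{proof}[Proof (of Proposition~\ref{prop: loc})]
Write $f_R:=\beta(D/R)f$. Let $b\in C_c^\infty(\R^k)$ equal $1$ on the unit ball and put
\begin{equation*}
b_w(\xi):=b\big(R^{-2/3}\nabla_w\inn{\xi}{\Phi(w)}\big).
\end{equation*}
Then $A_tf_R=Tg(\,\cdot\,,t)+e(D;t)f$, where $g_w:=\chi(w)b_w(D)f_R$ and
\begin{equation*}
e(\xi;t):=\beta(\xi/R)\int e^{-it\inn{\xi}{\Phi(w)}}(1-b_w(\xi))\chi(w)\,\ud w.
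\end{equation*}

On the support of this integrand the gradient of the phase has length at least $R^{2/3}$, while all derivatives of the phase are $O(R)$. Each integration by parts in $w$ therefore gains $R^{-1/3}$, and $|e|+|\partial_te|\lesssim_NR^{-N}$ for $1\leq t\leq2$. So $f\mapsto\sup_{1\leq t\leq2}|e(D;t)f|$ has norm $O_N(R^{-N})$ on $L^2$. It is also uniformly bounded on $L^\infty$, and hence satisfies the desired estimate.

Fix a small $\varepsilon>0$ and decompose $g$ as in \S\ref{subsec: decomp}. It suffices to treat one piece, so we replace $g_w$ by $m_{\bq,w}(D)g_w$. This vanishes unless $\lambda\sim R$ and $d_1\lesssim R^{2/3}$. In that case \eqref{eq: lambda} gives
\begin{equation}\label{eq: lambda 1}
\lambda_1\gtrsim R^{1/3}.
\end{equation}
We have $\|g\|_\infty\lesssim\|f\|_\infty$. By Plancherel's theorem and \eqref{eq: count 1}, also $\|g\|_2^2\lesssim_\varepsilon R^\varepsilon\lambda_1^{-1/h}\|f\|_2^2$. Proposition~\ref{prop: xray} therefore yields
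\begin{equation}\label{eq: top}
\int\big((Tg)^*\big)^{h+1}\lesssim_\varepsilon R^{2\varepsilon}\lambda_1^{-1/h}\|f\|_\infty^{h-1}\|f\|_2^2.
\end{equation}

For the $L^2$ bound, let $u$ be as in \eqref{eq: u}. Apply the Cauchy--Schwarz inequality to $\hat u(\zeta)=\int_K\hat G_w(\zeta)\,\ud w$ and use \eqref{eq: count 2}. This gives $\|u\|_2^2\lesssim_\varepsilon R^\varepsilon\lambda_1^{-1/h}\lambda_2^{-1}\|g\|_2^2$. By \eqref{eq: sobolev} and $\lambda=\lambda_1\lambda_2$,
\begin{equation}\label{eq: bottom}
\int\big((Tg)^*\big)^2\lesssim_\varepsilon R^{2\varepsilon}\lambda_1^{1-2/h}\|f\|_2^2.
\end{equation}

Combine \eqref{eq: top} and \eqref{eq: bottom} by H\"older's inequality, with weights $\frac{p-2}{h-1}$ and $\frac{h+1-p}{h-1}$ respectively. The resulting exponent of $\lambda_1$ is
\begin{equation*}
\frac{(h-2)(h+1-p)-(p-2)}{h(h-1)}=-\frac{p-h}{h}.
\end{equation*}
By \eqref{eq: lambda 1},
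\begin{equation*}
\int\big((Tg)^*\big)^p\lesssim_\varepsilon R^{2\varepsilon-(p-h)/(3h)}\|f\|_\infty^{p-2}\|f\|_2^2.
\end{equation*}
Taking $\varepsilon$ small and summing over the $O_\varepsilon((\log R)^L)$ pieces completes the proof.
\end{proof}

\section{Necessary conditions}\label{sec: nec}

\subsection{The slab example}

The following is the standard example from~\cite{IS}.

\begin{lemma}\label{lem: slab}
Let $\chi\geq0$ and $\chi(a)>0$. Suppose $\xi\neq0$, $\tau\neq0$ and $|P_\zeta(w)|\lesssim\dist(w-a,E)^m$ near $a$, where $E$ is a subspace of codimension $c\geq1$. Then $M_\Phi$ is unbounded on $L^p$ for $1<p\leq m/c$.
\end{lemma}

\begin{proof}
Let $F$ be a continuous, positive, non-increasing function on $(0,\infty)$ with $F(s)=s^{-1/p}/\log(1/s)$ for small $s$, and set $F(0):=\infty$. Put $f(y):=F(|\inn{\xi}{y}|)$ on a large open ball and $f:=0$ elsewhere. Then $f\in L^p$.

For $x$ in a set of positive measure, the number $t:=-\inn{\xi}{x}/\tau$ lies in $[1,2]$ and $x-t\Phi(K)$ lies in the ball. Since $\inn{\xi}{x-t\Phi(w)}=-tP_\zeta(w)$, for small $s_0$ we get
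\begin{equation*}
A_tf(x)\gtrsim\int_0^{s_0}\frac{s^{c-1-m/p}}{\log(1/s)}\,\ud s=\infty.
\end{equation*}
Approximating $f$ from below by smooth functions gives the result.
\end{proof}

\subsection{Translation-dilation invariant manifolds}

\begin{proof}[Proof (of Theorem~\ref{thm: TDI})]
The space $V$ consists of the functions $P_\zeta$. By its invariance, the tangent forms are exactly the forms of positive degree in $V$. Taking $E=E_Q$ in Definition~\ref{def: tangent} shows that $\fh$ is at least the right-hand side of \eqref{eq: h TDI}. Conversely, given $Q$ and $E$, differentiate $Q$ along $E$ as often as possible without annihilating it. This gives a form in $V$ of degree $\ord_EQ$ and rank at most $\codim E$. Thus \eqref{eq: h TDI} holds.

Let $Q$ attain the maximum and write $Q(\,\cdot\,-a)=P_{(\xi(a),\tau(a))}$. Then $\xi(a)\neq0$, and $\tau(a)$ is a polynomial in $a$. It is not the zero polynomial, because a suitable derivative of $Q$ is a non-zero constant. Choose $a$ with $\chi(a)>0$ and $\tau(a)\neq0$. Lemma~\ref{lem: slab} with $E=E_Q$, together with Theorem~\ref{thm: main}, gives i).

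For ii), let $W_s:=\{w:|Q(w-a)|\leq s\}$. Majorise the characteristic function of $[-s,s]$ by a non-negative function with spectrum in $[-1/s,1/s]$. Then \eqref{eq: decay} gives
\begin{equation*}
s^{1/\fh}\lesssim\int_{W_s}\chi\lesssim s\int_{|y|\leq1/s}|\hat\mu(y\xi(a))|\,\ud y\lesssim s^\rho\qquad\textrm{as $s\to0$.}
\end{equation*}
Hence $\max\{2,\fh\}\leq1/\rho$, and Theorem~\ref{thm: main} applies.
\end{proof}

The table in the introduction follows from \eqref{eq: h TDI}. The first row is clear. For the second, a form of rank $c$ has non-zero restriction to some $c$-dimensional coordinate subspace, so its degree is at most $cd$; equality holds for $w_1^d$. For the third, a harmonic form of rank $1$ is linear, and $\mathrm{Re}(w_1+iw_2)^d$ has rank $2$.

\subsection{Good functions and holomorphic curves}

\begin{proof}[Proof (of Corollary~\ref{cor: good})]
i) The sublevel set estimate passes to uniform limits, so every tangent form $Q$ satisfies $|\{y\in B(0,1):|Q(y)|<s\}|\lesssim_Qs^\alpha$. If $\ord_EQ\geq1$, this set has measure $\gtrsim_Qs^{\codim E/\ord_EQ}$ for small $s$. Hence $\fh\leq1/\alpha$.

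ii) Condition \eqref{eq: type} holds with $L=N$ and each $P_\zeta$ is harmonic. So every tangent form is $\mathrm{Re}(cz^m)$ with $m\leq N$. Such a form vanishes to order at most $1$ along a line, which gives $\fh\leq N/2$.

For the converse, the components of $\Phi$ are linearly independent on every open set. Hence the Wronskian $\det(\Phi,\Phi',\dots,\Phi^{(N-1)})$ is non-zero at some point $a$ with $\chi(a)>0$. There is then a complex affine function on $\C^N$, equal to $1$ at the origin, whose composition with $\Phi$ vanishes to order $N$ at $a$. Apply Lemma~\ref{lem: slab} to its real part, with $E=\{0\}$.
\end{proof}

\appendix

\section{Proof of the decoupling theorem}\label{sec: appendix}

\subsection{Planks and rescaling}

Let $Q$ be a complex form of degree $m\geq1$ on a real Euclidean space. Define the \textit{planks}
\begin{equation*}
\Pi(a,\delta,C):=\{P\in\bA_Q:|\delta^{-m}P(a+\delta\,\cdot\,)|\leq C\}.
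\end{equation*}
For a subspace $E$, let $\fd_p(Q,E)$ be the infimum of those $\gamma\geq0$ such that
\begin{equation*}
\Dec_p\{\Pi(a,\delta,C):a\in\mathcal{A}\}\lesssim_{Q,C,\gamma}\delta^{-\gamma}
\end{equation*}
for all $C\geq1$, all $0<\delta\leq1$ and all $\delta$-separated sets $\mathcal{A}\subseteq E\cap B(0,C)$. Trivially $\fd_p(Q,E)\leq\frac12\dim E$.

Given orthonormal coordinates on $E$, let $\cD_\delta(E)$ be the dyadic partition of its unit cube, and let $a_B$ denote the corner of $B$. For a suitable $C=C_Q$,
\begin{equation}\label{eq: inclusion}
\Sigma_{\delta^m}(B)\subseteq\Pi(a_B,\delta,C)\qquad\textrm{for all $B\in\cD_\delta(E)$.}
\end{equation}
Conversely, bounds for very thin neighbourhoods imply bounds for planks.

\begin{lemma}\label{lem: thin}
Let $\gamma\geq0$. Suppose that for every $\varepsilon>0$ there are a dyadic $\delta_1<1$ and $\eta>0$ with $\Dec_p\{\Sigma_\eta(B):B\in\cD_{\delta_1}(E)\}\leq\delta_1^{-\gamma-\varepsilon}$. Then $\fd_p(Q,E)\leq\gamma$.
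\end{lemma}

\begin{proof}
Consider the points of $\mathcal{A}$ in a dyadic cube of $E$ with corner $b$ and side $r$. The affine automorphism $P\mapsto r^{-m}P(b+r\,\cdot\,)$ of $\bA_Q$ maps $\Pi(a,\delta,C)$ onto $\Pi(a',\delta/r,C)$, where $a':=(a-b)/r$. This plank lies within $O_{Q,C}(\delta/r)$ of $Q(\,\cdot\,-a')$. So if $\delta/r$ is small enough in terms of $Q$, $C$ and $\eta$, we may decouple into the subcubes of side $\delta_1r$ with constant $\delta_1^{-\gamma-\varepsilon}$.

Start from the $O_C(1)$ unit cubes which meet $\mathcal{A}$ and iterate until $r\sim_{Q,C,\varepsilon}\delta$. Each cube then contains $O_{Q,C,\varepsilon}(1)$ points, and the total loss is $O_{Q,C,\varepsilon}(\delta^{-\gamma-\varepsilon})$.
\end{proof}

\subsection{Real and complex moment curves}

\begin{lemma}\label{lem: curve}
Let $E$ have dimension $e\in\{1,2\}$ and let $\ell\colon E\to\C$ be injective and real-linear. For $d\in\N$ and $h\geq1$, the form $\ell^d$ on $E$ satisfies
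\begin{equation*}
\fd_{2h}(\ell^d,E)\leq\frac e2-\frac{e\min\{d,h\}}{2h}.
\end{equation*}
\end{lemma}

\begin{proof}
Suppose first that $h=d$. There is an affine map $\bA_{\ell^d}\to\C^d$ which sends $\ell(\,\cdot\,-a)^d$ to $(\ell(a),\ell(a)^2,\dots,\ell(a)^d)$. Let $u_B$ be functions as in the definition of $\Dec_{2d}\{\Sigma_\eta(B):B\in\cD_\delta(E)\}$.

The products $u_{B_1}\cdots u_{B_d}$ and $u_{B_1'}\cdots u_{B_d'}$ are orthogonal unless there are $a_i\in B_i$ and $a_i'\in B_i'$ with
\begin{equation*}
\sum_{i=1}^d\ell(a_i)^j=\sum_{i=1}^d\ell(a_i')^j+O(\eta)\qquad\textrm{for $1\leq j\leq d$.}
\end{equation*}
By Newton's identities, these power sums determine a multiset of $d$ complex numbers. By compactness, if $\eta$ is small in terms of $\delta$, then the $a_i'$ are within $\delta$ of a permutation of the $a_i$. So each $d$-tuple of cubes interacts with $O_d(1)$ others, and
\begin{equation*}
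\Big\|\sum_Bu_B\Big\|_{2d}^{2d}\lesssim_d\int\Big(\sum_B|u_B|^2\Big)^d\leq\Big(\sum_B\|u_B\|_{2d}^2\Big)^d.
\end{equation*}
Lemma~\ref{lem: thin} now gives $\fd_{2d}(\ell^d,E)=0$.

The part of degree $d-1$ of a polynomial in $\Pi(a,\delta,C)$ determines $a$ up to $O_{\ell,C}(\delta)$. Thus the planks have bounded overlap and $\fd_2(\ell^d,E)=0$. Also $\fd_\infty(\ell^d,E)\leq e/2$.

To interpolate, let $\psi_a$ equal $1$ on $\Pi(a,\delta,C)$ and be supported in $\Pi(a,\delta,2C)$. We may take these functions to be affine pull-backs of a single bump function. For any affine $\cL$, the multipliers $\psi_a\circ\cL$ are then uniformly bounded on every $L^p$. Hence the operator $(u_a)_a\mapsto\sum_a(\psi_a\circ\cL)(D)u_a$ maps $\ell^2(L^p)$ to $L^p$ with norm $O(1)$, $O_\varepsilon(\delta^{-\varepsilon})$ and $O(\delta^{-e/2})$ for $p=2$, $2d$ and $\infty$ respectively. The Riesz--Thorin theorem gives the claim.
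\end{proof}

\subsection{Powers of linear forms}

The next lemma is a consequence of Macaulay's classical theory of inverse systems; see~\cite{IK} for background.

\begin{lemma}\label{lem: macaulay}
Let $F$ be a complex form of degree $m\geq1$ in $c$ variables, and put $d:=\lceil m/c\rceil$. The complex span of the partial derivatives of $F$, of all orders, contains $\ell^d$ for some complex linear form $\ell\neq0$.
\end{lemma}

\begin{proof}
Let $\mathcal{I}\subset\C[\partial_1,\dots,\partial_c]$ be the homogeneous ideal of operators which annihilate $F$. Operators of order $d$ and forms of degree $d$ are in perfect duality. Under this duality, the span of the derivatives of $F$ of degree $d$ is the annihilator of $\mathcal{I}_d$. Applying an operator of order $d$ to $\ell^d$ gives $d!$ times the value of its symbol at the coefficient vector of $\ell$. So it suffices to show that the elements of $\mathcal{I}_d$ have a common zero in $\C^c\setminus\{0\}$.

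Suppose they do not. Then $c$ generic elements of $\mathcal{I}_d$ have no such zero either, and so form a regular sequence. The quotient of the polynomial ring by this sequence has Hilbert series $(1+s+\dots+s^{d-1})^c$, and hence vanishes in degree $m>c(d-1)$. Thus $\mathcal{I}$ contains every operator of order $m$, which contradicts $F\neq0$.
\end{proof}

\subsection{Induction on subspaces}

\begin{proof}[Proof (of Theorem~\ref{thm: dec})]
For a subspace $E\subseteq\R^k$, let $\deg_EQ:=m-\ord_EQ$. This is the largest order of a derivative along $E$ which does not annihilate $Q$. Put
\begin{equation*}
\Gamma(E):=\min_{E''\subseteq E}\big(h\dim(E/E'')+\deg_{E''}Q\big).
\end{equation*}
The hypothesis of the theorem says that $\Gamma(\R^k)=m$. In view of \eqref{eq: inclusion}, it suffices to prove that
\begin{equation}\label{eq: induction}
\fd_{2h}(Q,E)\leq\frac{\dim E}2-\frac{\Gamma(E)}{2h}
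\end{equation}
for every $E$. We induct on $\dim E$. If $\deg_EQ=0$, which includes the case $E=\{0\}$, then $\Gamma(E)=0$ and \eqref{eq: induction} is the trivial bound.

Suppose $\deg_EQ\geq1$. Let $\cM_E$ be the complex span of the restrictions to $E$ of all partial derivatives of $Q$. This space is graded, is closed under differentiation and has top degree $\deg_EQ$. Let $d$ be the largest integer such that $\ell^d\in\cM_E$ for some non-zero real-linear map $\ell\colon E\to\C$. Lemma~\ref{lem: macaulay} shows that $d\geq1$. Put $E':=\ker\ell$, let $E_1$ be its orthogonal complement in $E$, and let $e:=\dim E_1\in\{1,2\}$. We claim that
\begin{align}
\label{eq: claim 1}\fd_{2h}(Q,E)&\leq\fd_{2h}(\ell^d|_{E_1},E_1)+\fd_{2h}(Q,E'),\\
\label{eq: claim 2}\Gamma(E)&\leq e\min\{d,h\}+\Gamma(E').
\end{align}
Together with Lemma~\ref{lem: curve} and the induction hypothesis for $E'$, these give \eqref{eq: induction}.

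To prove \eqref{eq: claim 1}, use coordinates adapted to $E=E'\oplus E_1$, so that the cubes of $\cD_\delta(E)$ are products $B'\times B_1$. There is a homogeneous constant coefficient operator $\mathcal{O}$ of order $m-d$ with $(\mathcal{O}Q)|_E=\ell^d$. The affine map $P\mapsto(\mathcal{O}P)|_{E_1}$ sends $Q(\,\cdot\,-a'-a_1)$ to $\ell(\,\cdot\,-a_1)^d$ whenever $a'\in E'$ and $a_1\in E_1$. It therefore sends $\Sigma_{\delta^m}(B'\times B_1)$ into a $\delta$-plank for $\ell^d|_{E_1}$ at $a_{B_1}$, whatever $B'$ may be. So we may decouple into the groups of cubes with a common $B_1$, with exponent $\fd_{2h}(\ell^d|_{E_1},E_1)$.

Within one group, \eqref{eq: inclusion} places the sets in planks for $Q$ at $\delta$-separated points of $a_{B_1}+E'$. After a translation, these decouple with exponent $\fd_{2h}(Q,E')$. Taking $\delta$ small, we obtain \eqref{eq: claim 1} from Lemma~\ref{lem: thin}.

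To prove \eqref{eq: claim 2}, let $E''\subseteq E'$ attain the minimum which defines $\Gamma(E')$. If $d\geq h$, then
\begin{equation*}
\Gamma(E)\leq h\dim(E/E'')+\deg_{E''}Q=he+\Gamma(E').
\end{equation*}
Suppose instead that $d<h$. Take a form in $\cM_E$ of degree $\deg_EQ$ and differentiate it along $E''$ as often as possible without annihilating it. The result is a form in $\cM_E$ of degree at least $\deg_EQ-\deg_{E''}Q$, which depends only on the $\dim(E/E'')$ variables transverse to $E''$. By Lemma~\ref{lem: macaulay} and the maximality of $d$, its degree is at most $d\dim(E/E'')$. Hence
\begin{equation*}
\Gamma(E)\leq\deg_EQ\leq de+d\dim(E'/E'')+\deg_{E''}Q\leq de+\Gamma(E').
\end{equation*}
This proves \eqref{eq: claim 2} and closes the induction.
\end{proof}

\end{document}
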